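\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}

\begin{document}

\title[Curves dominated by smooth curves on a fixed surface]
{Very general curves are not dominated by smooth curves on a fixed surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be an arbitrary smooth complex projective surface, and let $C$ be a very general curve of genus $g$. We show that no smooth curve on $S$ admits a non-constant morphism to $C$ in either of two situations:
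(1) $g\geq 11$;
(2) $S=\mathbb{P}^2$ and $g\geq 9$.
It follows that, for $g\geq 9$, no variety dominating $C$ is birational to a normal hypersurface.
\end{abstract}

\maketitle

\section{Introduction}
Let $S$ be a smooth complex projective surface and $C$ a smooth projective curve of genus $g$. Whether a curve with general moduli can move on a fixed surface is a classical question. Castorena and Ciliberto \cite{cc} proved that, for $g\geq 22$, the curves of genus $g$ in a linear system on a surface have at most $2g+1$ moduli. Castryck and Voight \cite{cv} computed the number of moduli of nondegenerate curves on toric surfaces; such curves have general moduli only for $g\leq 4$.

These results concern $C$ itself. If we ask only that some \emph{covering} of $C$ lie on $S$, then counting parameters is of no use, since the genus of the covering and the dimension of its linear system are unbounded. For $S=\mathbb{P}^2$ we meet the folklore question whether every curve is dominated by a smooth plane curve. We answer it in the negative, and we obtain a bound on the genus which does not depend on the surface.

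\begin{thm}\label{main}
Let $S$ be a smooth projective surface. Then a very general curve of genus $g\geq 11$ is not dominated by any smooth curve on $S$.
\end{thm}

For the plane the bound can be lowered.

\begin{thm}\label{plane}
A very general curve of genus $g\geq 9$ is not dominated by any smooth plane curve.
\end{thm}

\begin{cor}\label{Qbar}
A very general curve of genus $g\geq 11$ is not dominated by any smooth complex curve lying on a smooth projective surface defined over $\overline{\mathbb{Q}}$. In particular it is not dominated by any smooth curve on a smooth projective toric surface.
\end{cor}

\begin{cor}\label{normal}
Let $X$ be a smooth projective variety of dimension at least two, and $C$ a very general curve of genus $g\geq 11$. Then no normal prime divisor of $X$ has a dominant rational map to $C$. If $X$ is a projective space, the same is true for $g\geq 9$.
\end{cor}

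We now describe the earlier work behind the proofs. Pencils of small degree on a curve $D\subset S$ come from the surface; see Serrano \cite{se}. Results of this kind apply when the degree of $D\to C$ is small compared with $D^2$, whereas we have to treat every degree. For this we study the ideal sheaves in $S$ of the fibers of $D\to C$ by means of the stability conditions of Bridgeland \cite{br} and Arcara--Bertram \cite{ab}. Their use in problems of Reider type is due to Arcara and Bertram \cite{ab2}, and the estimate for the rank of a destabilizing subobject is of the kind found in \cite{abch}. Proposition~\ref{second} is a form of the positivity lemma of Bayer and Macr\`{\i} \cite{bm}, which rests on \cite{ap}; we prove it directly with Lazarsfeld's kernel bundles \cite{la}. The new ingredient is Proposition~\ref{first}, which turns the generality of $C$ into an instability statement.

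Some comments on the statements are in order. First, nothing is assumed about the canonical class or the irregularity of $S$, nor about the ampleness of the curve. Second, smoothness cannot be dropped, since every curve has a nodal plane model. Finally, we do not claim that the bounds are optimal. A general curve of genus at most $3$ is dominated by a smooth plane curve, and a general curve of genus $6$ lies on the quintic Del Pezzo surface. Our method leaves open the cases $7\leq g\leq 10$ of Theorem~\ref{main} and $4\leq g\leq 8$ of Theorem~\ref{plane}.

\medskip
\noindent{\bf Notation and conventions.}
The ground field is $\mathbb{C}$. Smooth curves and surfaces are projective and connected. A curve is \emph{very general} if it lies outside a countable union of proper closed subsets of $M_g$; this union may depend on the given $S$ or $X$. A sheaf on a curve $D\subset S$ is also viewed as a sheaf on $S$, and $\Hom$, $\Ext$ and $\ch$ are taken in $D^b(S)$. We write $r(E)=\ch_0(E)$, and $\cH^i(E)$ for the cohomology sheaves of a complex $E$.

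\section{Preliminaries and proofs of Corollaries}\label{prelim}
Let $D\subset S$ be a smooth curve and $\varphi:D\to C$ a morphism of degree $e\geq 1$. The graph of $\varphi$ embeds $D$ in $S\times C$. Denote by $N$ its normal bundle, and set $\Theta=\varphi^*T_C$. We have an exact sequence
\begin{equation}\label{Nseq}
0\to \Theta\to N\to \cO_D(D)\to 0.
\end{equation}
A line bundle of degree $l$ on $D$ has Chern character $(0,D,l-D^2/2)$ on $S$. Hence
\begin{equation}\label{chN}
\ch(N)=(0,\,2D,\,-e(2g-2)).
\end{equation}
For $p\in C$ we denote by $Z_p$ the fiber $\varphi^{-1}(p)$, and by $\cI_p\subset\cO_S$ its ideal sheaf. Thus $\ch(\cI_p)=(1,0,-e)$.

The generality of $C$ enters only through the next lemma.

\begin{lemma}\label{general}
Fix $S$ and $g\geq 3$. A very general curve $C$ of genus $g$ has the following properties.
\begin{enumerate}
\item If $M$ is a line bundle of degree $m$ on $C$, then $h^0(M)\geq 2$ implies $m\geq g/2+1$, and $h^0(M)\geq 3$ implies $m\geq 2g/3+2$.
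\item Every morphism $C\to\Pic S$ is constant.
\item For every smooth curve $D\subset S$ and every non-constant $\varphi:D\to C$, the composite $H^1(T_C)\to H^1(\Theta)\to H^1(N)$ is zero, and $D^2>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Statement (1) is contained in the Brill--Noether theorem \cite{gh}. For (2), recall that a very general Jacobian is simple, and that only countably many curves have Jacobian isogenous to a factor of $\Pic^0S$.

For (3), let $\mathcal{C}\to B$ be the universal curve over a moduli space with level structure. In the relative Hilbert scheme of $S\times\mathcal{C}\to B$, the graphs in question form an open subset. Write it as a union of countably many smooth varieties $B_i$. By generic smoothness, for very general $b\in B$ every $B_i\to B$ is smooth at all points over $b$. So, given any first order deformation of $C=\mathcal{C}_b$, the graph of $\varphi$ extends to the induced deformation of $S\times C$. The obstruction to such an extension is the image of the Kodaira--Spencer class in $H^1(N)$. This proves the vanishing.

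The trace map shows that $H^1(T_C)\to H^1(\Theta)$ is injective. Therefore \eqref{Nseq} gives $h^0(\cO_D(D))\geq 3g-3\geq 2$, and so $D^2>0$.
\end{proof}

Let us deduce the corollaries from the theorems.

\begin{proof}[Proof of Corollary~\ref{Qbar}]
There are only countably many such surfaces.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{normal}]
Embed $X$ in a projective space, by the identity if $X$ is itself one. Consider linear subspaces $\Lambda$ of codimension $\dim X-2$. Those defined over $\mathbb{Q}$ are countable in number, so we may choose $C$ very general with respect to all the smooth surfaces $X\cap\Lambda$ which they cut out. Let $V\subset X$ be a normal prime divisor dominating $C$. Since $V$ is smooth in codimension one, for general $\Lambda$ the surface $X\cap\Lambda$ is smooth and $V\cap\Lambda$ is a smooth curve dominating $C$. The subspaces defined over $\mathbb{Q}$ are Zariski dense in the Grassmannian. This contradicts Theorem~\ref{main}, or Theorem~\ref{plane} if $X$ is a projective space.
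\end{proof}

\section{Preliminaries on stability}\label{stab}
Let $H$ be an ample $\mathbb{Q}$-divisor on $S$ and $c$ a rational number with $0<2c<H^2$. For $E\in D^b(S)$ set
\[
d(E)=H.\ch_1(E)+H^2\,r(E),\qquad
z(E)=\ch_2(E)+H.\ch_1(E)+c\,r(E),
\]
and set $\rho=\sqrt{H^2(H^2-2c)}$.

Let $\mathcal{T}$ be the category of coherent sheaves all of whose non-zero torsion free quotients have $d>0$. Let $\mathcal{F}$ be that of torsion free sheaves all of whose subsheaves have $d\leq 0$. The complexes $E$ with $\cH^{-1}(E)\in\mathcal{F}$, $\cH^0(E)\in\mathcal{T}$ and no other cohomology form an abelian category $\mathcal{A}$, on which $d\geq 0$. Define the slope $\nu=z/d$ on $\mathcal{A}$, with $\nu=+\infty$ if $d=0$.

We use the following theorem; see \cite{br}, \cite{ab} and \cite[\S 6]{ms}. In the notation of \cite{ms} we have $B=-H$ and $\omega=(\rho/H^2)H$.

\begin{thm}\label{tilt}
A non-zero object of $\mathcal{A}$ with $d=0$ has $z>0$. Every object of $\mathcal{A}$ has a Harder--Narasimhan filtration with respect to $\nu$. Every semistable object $E$ satisfies
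\begin{equation}\label{BG}
d(E)^2\geq 2H^2\,r(E)z(E)+\rho^2r(E)^2.
\end{equation}
\end{thm}

We call an object of $\mathcal{A}$ \emph{nonnegative} (resp.\ \emph{negative}) if all its Harder--Narasimhan factors have $\nu\geq 0$ (resp.\ $\nu<0$). Nonnegative objects have $z\geq 0$ and are closed under extensions and quotients. Sheaves of finite length are nonnegative. There is no non-zero morphism from a nonnegative object to a negative one. Every $E\in\mathcal{A}$ has a unique \emph{decomposition}
\[
0\to P\to E\to Q\to 0
\]
in $\mathcal{A}$ with $P$ nonnegative and $Q$ negative.

\begin{lemma}\label{rank}
Let $E\in\mathcal{T}$ have the decomposition above. Then $P$ is a sheaf, and
\[
d(P)\geq\rho\, r(P),\qquad d(Q)\geq-\rho\, r(Q).
\]
If $E$ is torsion free of rank one, then every subobject of $E$ in $\mathcal{A}$ is a torsion free sheaf, and a subobject of rank one is a subsheaf.
\end{lemma}
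\begin{proof}
By \eqref{BG}, a semistable object with $rz\geq 0$ has $d\geq\rho|r|$. Apply this to the factors of $P$ of positive rank and to the factors of $Q$ of negative rank. Since the other factors have $d\geq 0$, the inequalities follow.

Any subobject $E'$ of $E$ is a sheaf, because $\cH^{-1}(E')\subset\cH^{-1}(E)=0$. The kernel of the sheaf map $E'\to E$ is $\cH^{-1}(E/E')$, which is torsion free. This gives the remaining assertions.
\end{proof}

\begin{lemma}\label{line}
Let $D$ be a smooth curve on $S$ with $D^2>0$, and fix positive rational numbers $t$, $c$ with $2c<t^2D^2$.
\begin{enumerate}
\item If $H$ is sufficiently close to $tD$, then $\cO_D(D)$ is nonnegative.
\item A line bundle in $\mathcal{T}$ whose class is proportional to $H$ is semistable.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $E=\cO_S(B)$ lie in $\mathcal{T}$, and set $\delta=d(E)$. The function $f(u)=(u^2-\rho^2)/(2H^2u)$ is increasing for $u>0$. The first Harder--Narasimhan factor $E_1$ of $E$ has $r(E_1)\geq 1$ and $0<d(E_1)\leq\delta$. So \eqref{BG} gives
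\[
\nu(E_1)\leq f\bigl(d(E_1)/r(E_1)\bigr)\leq f(\delta).
\]
A direct computation shows that
\begin{equation}\label{defect}
\delta f(\delta)-z(E)=\frac{(H.B)^2-H^2B^2}{2H^2}.
\end{equation}
If $B$ is proportional to $H$, then $f(\delta)=\nu(E)$, and (2) follows.

Now let $B=D$, and decompose $E$. We have $z(E)>0$, so $P\neq 0$, and
\[
z(E)\leq z(P)\leq f(\delta)\,(\delta-d(Q)).
\]
As $H$ tends to $tD$, the quantity \eqref{defect} tends to zero, while $f(\delta)$ and $\rho$ have positive limits. Hence we may assume that $d(Q)<\rho<H^2$. Lemma~\ref{rank} then gives $r(Q)\geq 0$, and so $P=\cI_W(D-A)$ for an effective or zero divisor $A$ and a finite subscheme $W$. Here $H.A=d(Q)<H^2$, so $A^2\leq H.A$ by the Hodge index theorem. Since $D$ is nef,
\[
z(Q)=\operatorname{length}W+D.A+H.A-A^2/2\geq 0.
\]
Thus $Q=0$. Finally $\cO_D(D)$ is a quotient of $\cO_S(D)$ in $\mathcal{A}$, because $\cO_S\in\mathcal{T}$.
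\end{proof}

\section{An overview of the proof of the theorems}\label{overview}
From now on $C$ is as in Lemma~\ref{general}, and we suppose that a smooth curve $D\subset S$ and a non-constant morphism $\varphi:D\to C$ exist. We treat two cases together as long as possible:
\begin{enumerate}
\item[(A)] $S$ is arbitrary and $g\geq 11$; here we set $h=g-1$.
\item[(B)] $S=\mathbb{P}^2$ and $g\geq 9$; here we set $h=g$.
\end{enumerate}
Set
\[
\varepsilon=\frac{e}{D^2},\qquad
\tau=\max\Bigl\{h\varepsilon,\ \frac12-(g-1)\varepsilon\Bigr\}.
\]
Averaging the two terms shows that $\tau\geq 1/4$. From $\varepsilon\leq\tau/h$ and $1\leq 2\tau+2(g-1)\varepsilon$ we also get $\varepsilon\leq\tau^2(2h+2g-2)/h^2$. The coefficient of $\tau^2$ is at most $2/5$ in case (A) and at most $34/81$ in case (B). Hence
\begin{equation}\label{tau}
\tau\geq\frac14,\qquad \tau^2>\frac94\,\varepsilon .
\end{equation}
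In case (B), the Hurwitz formula gives
\begin{equation}\label{hurwitz}
(2g-2)\varepsilon<1,\qquad\text{so that}\qquad \varepsilon<\frac1{16},\quad \tau<\frac9{16}.
\end{equation}

In \S~\ref{ineq} we prove two inequalities, one for each term in the definition of $\tau$. They imply that $\cI_p$ is unstable for $H$ near $tD$ with $t$ slightly less than $\tau$. In \S~\ref{divisor} we use \eqref{tau} to see that the destabilizing subobject has rank one, so that the fibers $Z_p$ lie on curves of small degree. These curves sweep out a divisor $Y\subset S\times C$ containing $D$. In \S~\ref{adjunction} we compare the adjunction formulas for $D$ on $S$ and on $Y$. This leads to a contradiction, in \S~\ref{caseA} for (A) and in \S~\ref{caseB} for (B).

\section{Two inequalities}\label{ineq}
In this section $H$ and $c$ are as in \S~\ref{stab}.

\begin{lemma}\label{point}
Let $Q$ be a negative object and $\psi:\Theta\to Q$ a non-zero morphism. Then $\Ext^1(\cO_s,\Theta)\to\Ext^1(\cO_s,Q)$ is injective for all but finitely many points $s\in D$.
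\end{lemma}
\begin{proof}
Let $R$ be the cone of $\psi$. It has cohomology in degrees $-1$ and $0$ only, and $0\to\cH^{-1}(Q)\to\cH^{-1}(R)\to\Theta$ is exact.

We claim that the torsion subsheaf $T$ of $\cH^{-1}(R)$ is zero. Since $\cH^{-1}(Q)$ is torsion free, $T$ embeds in $\Theta$. This embedding factors through $R[-1]$, so $\psi$ vanishes on $T$ and factors through $\Theta/T$. If $T\neq 0$, then $\Theta/T$ has finite length, and so $\psi=0$. This proves the claim.

Hence $\cH^{-1}(R)$ is locally free outside a finite set. For all but finitely many $s$ we therefore have $\Ext^1(\cO_s,\cH^{-1}(R))=0$ and $\Hom(\cO_s,\cH^0(R))=0$. For such $s$ we get $\Hom(\cO_s,R)=0$, which gives the injectivity.
\end{proof}

\begin{prop}\label{first}
Suppose that $\cO_D(D)$ is nonnegative, and that $\cI_p$ is nonnegative for infinitely many $p\in C$. Then $N$ is nonnegative. In particular
\[
H.D\geq e(g-1).
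\]
If moreover we are in case \textup{(B)} and $H=tD$ with $t\leq 3/4$, then
\[
H.D>e(g-1)+c.
\]
\end{prop}
\begin{proof}
Let $N\to Q$ be the negative quotient, and suppose that $Q\neq 0$. Since $\Hom(\cO_D(D),Q)=0$, the sequence \eqref{Nseq} shows that the composite $\psi:\Theta\to N\to Q$ is not zero.

Let $p$ be a point which is not a branch point of $\varphi$ and for which $\cI_p$ is nonnegative. Pulling back $0\to T_C\to T_C(p)\to\cO_p\to 0$, we obtain
\[
0\to\Theta\to\Theta(Z_p)\to\cO_{Z_p}\to 0.
\]
Let $\xi:\cO_{Z_p}\to\Theta[1]$ be its class. The component of $\xi$ in $\Ext^1(\cO_s,\Theta)$ is non-zero for each $s\in Z_p$, because $\Theta(Z_p)$ has no subsheaf of dimension zero.

The composite
\[
\cO_S\to\cO_{Z_p}\to\Theta[1]\to N[1]
\]
is the image in $H^1(N)$ of a class in $H^1(T_C)$. It vanishes by Lemma~\ref{general}~(3). Therefore $\cO_{Z_p}\to N[1]$ factors through $\cI_p[1]$. But $\Hom(\cI_p,Q)=0$, and hence $\psi[1]\circ\xi=0$. This holds for infinitely many $p$, contrary to Lemma~\ref{point}. Thus $N$ is nonnegative, and \eqref{chN} gives $z(N)=2H.D-e(2g-2)\geq 0$.

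Now suppose that we are in case (B) and that $H=tD$ with $t\leq 3/4$. The degree $n$ of $D$ is at least $6$, since the genus of $D$ is at least $9$. The natural map $T_S|_D\to N$ is an isomorphism wherever $\varphi$ is unramified. So $T_S\to N$ has kernel $T_S(-D)$ and cokernel of finite length. The bundle $T_S$ is slope stable of degree $3$, so $T_S\in\mathcal{T}$. We also have $T_S(-D)\in\mathcal{F}$, because $3-2n+2tn\leq 0$. Hence the cone of $T_S\to N$ lies in $\mathcal{A}$ and is a quotient of $N$. It is therefore nonnegative, and
\[
z(N)\geq z(T_S)=\tfrac32+3tn+2c>2c. \qedhere
\]
\end{proof}

\begin{prop}\label{second}
Suppose that $c=e$, and that $\cI_p$ is nonnegative for infinitely many $p\in C$. Then
\[
H.D\geq \tfrac12D^2-e(g-1).
\]
\end{prop}
\begin{proof}
For a line bundle $L$ of degree $l\geq 2g$ on $C$, define $\cK_L$ by
\[
0\to\cK_L\to H^0(L)\otimes\cO_S\to\varphi^*L\to 0.
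\]
Then $\ch(\cK_L)=(l+1-g,\,-D,\,D^2/2-el)$, so that
\[
z(\cK_L)=\tfrac12D^2-H.D-e(g-1).
\]
For $l>2g$ and any $p\in C$, evaluation at $p$ gives an exact sequence
\begin{equation}\label{Kseq}
0\to\cK_{L(-p)}\to\cK_L\to\cI_p\to 0.
\end{equation}

We claim that $\cK_L\in\mathcal{T}$ for $l\gg 0$. Suppose that $\cK_L$ has a non-zero quotient sheaf $G\in\mathcal{F}$. The kernel lies in a trivial bundle, so $H.c_1(G)\geq-H.D$. Since $d(G)\leq 0$, we get $r(G)\leq H.D/H^2$.

Fix $L_0$ of degree $2g$. A non-zero section of $L\otimes L_0^{-1}$ gives an injection $\cK_{L_0}\to\cK_L$. By \eqref{Kseq} its cokernel lies in $\mathcal{T}$, so the composite $\cK_{L_0}\to G$ is not zero. Hence
\[
\dim\Hom(\cK_{L_0},G)\geq h^0(L\otimes L_0^{-1}).
\]
On the other hand, $\cK_{L_0}$ is a quotient of a fixed sum of copies of $\cO_S(-jH)$ for some $j$. The number of sections of a torsion free sheaf is bounded in terms of its rank and its maximal slope \cite[\S 3.3]{hl}. Applied to $G(jH)$, this bounds the left-hand side independently of $L$ and $G$. The claim follows.

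Take such an $L$, and suppose that $z(\cK_L)>0$. Then the first Harder--Narasimhan factor $P$ of $\cK_L$ is a sheaf with $\nu(P)>0$. Since $z(\cI_p)=0$, the sheaves $\cI_p$ in the hypothesis are semistable of slope zero. So $P\to\cK_L\to\cI_p$ vanishes for infinitely many $p$. A section of $L$ is determined by its values at these points, and hence $P\to H^0(L)\otimes\cO_S$ is zero. This is a contradiction.
\end{proof}

\section{A divisor containing the graph}\label{divisor}
Fix an ample divisor $H_0$ on $S$. Let $k\subset\mathbb{C}$ be a countable algebraically closed field over which $S$, $H_0$, $C$, $D$ and $\varphi$ are defined. We call $p\in C(\mathbb{C})$ \emph{generic} if $p\notin C(k)$.

A generic point $p$ embeds $K=k(C)$ in $\mathbb{C}$. The group $\Aut(\mathbb{C}/K)$ acts on the scheme $S$ and permutes the $e$ points of $Z_p$ transitively. If $H$ is defined over $k$, this action preserves $d$, $z$ and $\mathcal{A}$. By uniqueness, it preserves the decomposition of every invariant object.

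\begin{prop}\label{Y}
There is a prime divisor $Y\subset S\times C$, defined over $k$ and containing the graph of $\varphi$, whose fibers $A$ over $C$ satisfy
\[
A.D\leq\bigl(\tau-\sqrt{\tau^2-2\varepsilon}\,\bigr)D^2.
\]
\end{prop}
\begin{proof}
By \eqref{tau} we can choose a rational number $t<\tau$, as close to $\tau$ as we like, with $t^2>9\varepsilon/4$. Set $c=e$. In case (A) set $H=tD+\eta H_0$ with $\eta>0$ small and rational; in case (B) set $H=tD$. Then
\[
H.D<\tau D^2,\qquad H^2>\tfrac94e,\qquad \rho>\tfrac13H^2,
\]
and $\cO_D(D)$ is nonnegative by Lemma~\ref{line}.

If $\cI_p$ were nonnegative for infinitely many $p$, Propositions~\ref{first} and~\ref{second} would give $H.D\geq\tau D^2$. (In case (B), note that $t<3/4$ by \eqref{hurwitz}.) Hence there is a generic point $p$ for which the decomposition
\[
0\to P\to\cI_p\to Q\to 0
\]
has $Q\neq 0$. Then $z(P)=-z(Q)>0$. Lemma~\ref{rank} gives
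\[
H^2=d(\cI_p)\geq(2r(P)-1)\rho,
\]
so $r(P)=1$. Thus $P$ is a subsheaf $\cI_W(-A')$ of $\cI_p$, where $A'$ is effective or zero and $W$ is finite. From $d(P)\geq\rho$ we get
\[
H.A'\leq H^2-\rho .
\]
In particular $A'^2\leq H.A'$ by the Hodge index theorem. Since
\[
0<z(P)=A'^2/2-\operatorname{length}W-H.A'+e,
\]
the length of $W$ is less than $e$. Hence $A'$ contains a point of $Z_p$.

The divisor $A'$ is invariant under $\Aut(\mathbb{C}/K)$. So it is defined over $K$, and one of its $K$-irreducible components contains all of $Z_p$. Let $Y$ be the closure of this component in $S\times C$, with its reduced structure. It contains the graph of $\varphi$, and its fibers satisfy
\[
A.D\leq H.A'/t\leq(H^2-\rho)/t.
\]
The right-hand side tends to the asserted bound as $t\to\tau$ and $\eta\to 0$. Since $A.D$ is an integer, that bound holds once $t$ is close enough to $\tau$ and $\eta$ is small enough.
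\end{proof}

\section{Adjunction on the divisor}\label{adjunction}
Denote by $A_p\subset S$ the fiber of $Y$ over $p$. Since $A_p$ meets $D$ and $D^2>0$, we have $A.D>0$. Set
\[
a=\frac{A.D}{D^2},\qquad x=\frac{e}{A.D},\qquad\text{so that}\qquad \varepsilon=ax.
\]
Proposition~\ref{Y} says that $a$ is at most the smaller root of $u^2-2\tau u+2\varepsilon$. By \eqref{tau}, this polynomial is negative at $u=\sqrt{\varepsilon}$. Therefore
\begin{equation}\label{ax}
a^2<\varepsilon<x^2,\qquad \tau\leq x+\frac a2<\frac32x.
\end{equation}
Combining this with $\tau\geq 1/4$ and $\tau\geq hax$, we obtain
\begin{equation}\label{sixth}
x>\frac16,\qquad a<\frac{3}{2h}<1.
\end{equation}
Since $a<1$ and $D$ is nef, no $A_p$ contains $D$. In particular $Y\neq D\times C$, and so $Y\to S$ is surjective. Let $m$ be its degree.

By Lemma~\ref{general}~(2) and the seesaw principle, $\cO(Y)\cong\cO_S(A)\boxtimes M$ for a line bundle $M$ of degree $m$ on $C$. The map $p\mapsto A_p$ is a morphism $C\to|A|$ which pulls $\cO(1)$ back to $M$.

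\begin{lemma}\label{m}
We have $m\geq 10$ in case \textup{(A)} and $m\geq 8$ in case \textup{(B)}.
\end{lemma}
\begin{proof}
Suppose that the image of $C\to|A|$ is a line. Then $m\geq 6$ by Lemma~\ref{general}~(1). A general member of this pencil contains $m$ distinct reduced fibers of $\varphi$ and does not contain $D$. So $me\leq A.D$, that is, $x\leq 1/m\leq 1/6$. This contradicts \eqref{sixth}. Hence $h^0(M)\geq 3$, and $m\geq 2g/3+2$.
\end{proof}

\begin{prop}\label{halphen}
We have
\begin{equation}\label{H}
1\leq 2x+a+(2g-2)\varepsilon-m(x^2-\varepsilon).
\end{equation}
\end{prop}
\begin{proof}
We first show that $Y$ is smooth at a general point of the graph, by differentiating its equation as in \cite{el}. Locally on $C$, with coordinate $u$, the divisor $Y$ is defined by sections $G(u)\in H^0(\cO_S(A))$. Since $Y\to S$ is generically \'etale, for general $p$ the section $(dG/du)(p)$ vanishes on no component of $A_p$. If $Y$ were singular along the graph, this section would vanish on $Z_p$, and we would have $A^2\geq e$. However, $A^2\leq a^2D^2<e$ by the Hodge index theorem and \eqref{ax}.

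Let $\sigma:\tilde Y\to Y$ be the minimal resolution of the normalization of $Y$. As $Y$ is Gorenstein, $K_{\tilde Y}=\sigma^*K_Y-\Delta$, where $\Delta$ is effective and lies over the singular locus of $Y$. The strict transform $\tilde D$ of the graph is isomorphic to $D$ and is not a component of $\Delta$. Moreover $K_Y$ is the restriction of $(K_S+A)\boxtimes(K_C+M)$. The adjunction formulas on $S$ and on $\tilde Y$ give
\[
K_S.D+D^2=K_{\tilde Y}.\tilde D+\tilde D^2
\leq K_S.D+A.D+e(2g-2+m)+\tilde D^2 .
\]

Let $\pi:\tilde Y\to S$ be the projection and $F$ a fiber of $\tilde Y\to C$. We have $F^2=0$, $F\not\equiv 0$ and
\[
(\tilde D-x\,\pi^*D).F=e-x\,A.D=0.
\]
The Hodge index theorem gives $(\tilde D-x\,\pi^*D)^2\leq 0$, that is, $\tilde D^2\leq(2x-mx^2)D^2$. Substituting this above and dividing by $D^2$, we obtain \eqref{H}.
\end{proof}

Since $x^2>\varepsilon$, the inequality \eqref{H} stays true when $m$ is replaced by a smaller number.

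\section{The case $g\geq 11$}\label{caseA}
\begin{proof}[Proof of Theorem~\ref{main}]
In case (A), the definition of $\tau$ and \eqref{ax} give
\[
20\,ax\leq(2g-2)\varepsilon\leq 2x+a.
\]
Together with \eqref{H} for $m=10$, this yields
\[
a(20x-1)\leq 2x,\qquad 10x^2-4x+1\leq a(10x+2).
\]
We have $20x-1>0$ by \eqref{sixth}. Eliminating $a$, we find
\[
200x^3-110x^2+20x-1\leq 0.
\]
The derivative of this cubic is $20(5x-1)(6x-1)$. Its minimum on $x\geq 1/6$ is therefore taken at $x=1/5$, where its value is $1/5$. This contradicts \eqref{sixth}.
\end{proof}

\section{The case $S=\mathbb{P}^2$ and $g\geq 9$}\label{caseB}
In case (B) we have $A\equiv aD$. We apply Proposition~\ref{first} a second time, now with a larger value of $c$.

\begin{lemma}\label{again}
In case \textup{(B)} we have $(2g-1)\varepsilon+x^2\leq 2x+a$.
\end{lemma}
\begin{proof}
Set $t=x+a/2$ and $H=tD$. By \eqref{hurwitz} and \eqref{ax} we have $a<1/4$. Then \eqref{H} for $m=8$ and \eqref{hurwitz} give $8x^2-2x<3/4$. Hence $x<1/2$ and $t<3/4$.

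Choose a rational number $\gamma$ with $\varepsilon<\gamma<(x^2+\varepsilon)/2$, and set $c=\gamma D^2$. Since $t^2=x^2+\varepsilon+a^2/4$, we have $t^2-2\gamma>a^2/4$. So $2c<H^2$ and $2\rho>H.A$.

Let $p$ be a generic point, and consider the exact sequence
\[
0\to\cO_S(-A_p)\to\cI_p\to E\to 0,
\]
where $E\subset\cO_{A_p}$ is the ideal of $Z_p$. We compute
\[
d(\cO_S(-A))=t(t-a)D^2>0,\quad z(\cO_S(-A))=c-e>0,\quad d(E)=H.A,\quad z(E)=0.
\]
By Lemma~\ref{line}~(2), $\cO_S(-A_p)$ is nonnegative.

We claim that $E$ is nonnegative as well. Let $0\to P\to E\to Q\to 0$ be its decomposition, and suppose that $Q\neq 0$. Then $P\neq 0$, as $z(E)=0$. Lemma~\ref{rank} gives $H.A\geq 2\rho\,r(P)$, so $P$ is a torsion sheaf. Its torsion free subsheaf $\cH^{-1}(Q)$ is zero, and so $P$ is a subsheaf of $E$. The curve $A_p$ is reduced, and $\Aut(\mathbb{C}/K)$ permutes its components transitively and preserves $P$. Thus $P$ coincides with $E$ at the generic point of every component. Then $Q$ has finite length, and cannot be negative. This proves the claim.

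It follows that $\cI_p$ is nonnegative for every generic $p$. By Lemma~\ref{line}~(1) and Proposition~\ref{first}, we have $t>(g-1)\varepsilon+\gamma$. Now let $\gamma$ tend to $(x^2+\varepsilon)/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{plane}]
Since $2g-1\geq 17$, Lemma~\ref{again} and \eqref{H} for $m=8$ give
\[
a(17x-1)\leq x(2-x),\qquad 9x^2-4x+1\leq a(7x+2).
\]
We have $17x-1>0$ by \eqref{sixth}. Eliminating $a$, we find
\[
160x^3-89x^2+17x-1\leq 0.
\]
The derivative $480x^2-178x+17$ has negative discriminant, so this cubic is increasing. Its value at $x=1/6$ is $11/108$. This contradicts \eqref{sixth}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ap} D.~Abramovich and A.~Polishchuk, \emph{Sheaves of $t$-structures and valuative criteria for stable complexes}, J. Reine Angew. Math. \textbf{590} (2006), 89--130.

\bibitem{ab2} D.~Arcara and A.~Bertram, \emph{Reider's theorem and Thaddeus pairs revisited}, Grassmannians, moduli spaces and vector bundles, Clay Math. Proc. \textbf{14}, Amer. Math. Soc., 2011, 51--68.

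\bibitem{ab} D.~Arcara and A.~Bertram, \emph{Bridgeland-stable moduli spaces for $K$-trivial surfaces}, J. Eur. Math. Soc. \textbf{15} (2013), 1--38.

\bibitem{abch} D.~Arcara, A.~Bertram, I.~Coskun, and J.~Huizenga, \emph{The minimal model program for the Hilbert scheme of points on $\mathbb{P}^2$ and Bridgeland stability}, Adv. Math. \textbf{235} (2013), 580--626.

\bibitem{bm} A.~Bayer and E.~Macr\`{\i}, \emph{Projectivity and birational geometry of Bridgeland moduli spaces}, J. Amer. Math. Soc. \textbf{27} (2014), 707--752.

\bibitem{br} T.~Bridgeland, \emph{Stability conditions on $K3$ surfaces}, Duke Math. J. \textbf{141} (2008), 241--291.

\bibitem{cc} A.~Castorena and C.~Ciliberto, \emph{On a theorem of Castelnuovo and applications to moduli}, Kyoto J. Math. \textbf{51} (2011), 633--645.

\bibitem{cv} W.~Castryck and J.~Voight, \emph{On nondegeneracy of curves}, Algebra Number Theory \textbf{3} (2009), 255--281.

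\bibitem{el} L.~Ein and R.~Lazarsfeld, \emph{Seshadri constants on smooth surfaces}, Ast\'erisque \textbf{218} (1993), 177--186.

\bibitem{gh} P.~Griffiths and J.~Harris, \emph{On the variety of special linear systems on a general algebraic curve}, Duke Math. J. \textbf{47} (1980), 233--272.

\bibitem{hl} D.~Huybrechts and M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, second ed., Cambridge Univ. Press, 2010.

\bibitem{la} R.~Lazarsfeld, \emph{Brill--Noether--Petri without degenerations}, J. Differential Geom. \textbf{23} (1986), 299--307.

\bibitem{ms} E.~Macr\`{\i} and B.~Schmidt, \emph{Lectures on Bridgeland stability}, Moduli of curves, Lect. Notes Unione Mat. Ital. \textbf{21}, Springer, 2017, 139--211.

\bibitem{se} F.~Serrano, \emph{Extension of morphisms defined on a divisor}, Math. Ann. \textbf{277} (1987), 395--413.
\end{thebibliography}

\end{document}
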